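\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\A{\mathbb{A}}\def\F{\mathbb{F}}\def\P{\mathbb{P}}
\def\bG{\mathbf{G}}\def\bJ{\mathbf{J}}
\def\M{\mathcal{M}}\def\Fl{\mathcal{F}\ell}
\def\fX{\mathfrak{X}}\def\fL{\mathfrak{L}}
\def\ov{\overline}\def\wh{\widehat}

\begin{document}
\title{On $p$-adic uniformization by lattices in classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a simple classical $p$-adic group of rank $r\geq2$, triality forms excluded. We construct a smooth projective variety of dimension $r$ in characteristic zero which is $p$-adically uniformized by a subgroup of finite index of $\Gamma$. Up to finite groups, $\Gamma$ is the largest linear quotient of the fundamental group of its Berkovich space. The varieties come from complete intersections in Shimura varieties all of whose points have basic reduction. There is no restriction on $p$ or on the ramification, and finitely many primes can be treated at once.
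\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This article extends $p$-adic uniformization of projective varieties from lattices in $PGL_n$ to lattices in the other classical groups.

Let $E$ be a finite extension of $\Q_p$ and $\Gamma\subset PGL_{r+1}(E)$ a torsion free lattice. By Mumford, Mustafin and Kurihara \cite{Mum,Mus,Ku}, the quotient of Drinfeld's space $\Omega^r_E$ by $\Gamma$ is a smooth projective variety of dimension $r$. The theorem of Cherednik and Drinfeld, generalized by Rapoport--Zink \cite{RZ} and Varshavsky \cite{Va}, identifies many such quotients with unitary Shimura varieties. One variety is then uniformized by a real lattice over $\C$ and by a $p$-adic lattice over $\C_p$. Shen \cite{Sh} used this to determine the Galois representations in the cohomology of these varieties.

These examples, like the later ones in \cite{KR,MV}, are built from Drinfeld spaces. The domains in flag varieties studied in \cite{PV} give essentially nothing else. For a general Shimura variety, a lattice in another $p$-adic group does appear, but it uniformizes only the tube over the basic locus, which is not proper. We show that this tube contains projective varieties which carry the whole lattice.

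For a smooth projective variety $Z$ over $\C_p$, let $Z^{an}$ be its Berkovich space. It is locally contractible and its topological fundamental group $\pi_1(Z^{an})$ is finitely presented, cf. \cite{Be,HL}. A lattice in a simple $p$-adic group of rank at least two is arithmetic. We call it \emph{trialitarian} if it comes from a group of type ${}^3D_4$ or ${}^6D_4$ over a number field.

\begin{theorem}\label{A}
Let $J$ be an absolutely simple adjoint group over $E$, of type $A$, $B$, $C$ or $D$ and of $E$-rank $r\geq2$. Let $\Gamma\subset J(E)$ be a lattice which is not trialitarian. Then there are a connected smooth projective variety $Z$ of dimension $r$ over $\C_p$, with ample canonical bundle, and a homomorphism $\theta:\pi_1(Z^{an})\to\Gamma$ with the following properties.
\begin{enumerate}
\item The image $\Gamma'$ of $\theta$ has finite index. Thus $Z^{an}=\Gamma'\backslash\Omega$, where $\Omega$ is the connected covering defined by $\ker\theta$.
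\item The space $\Omega$ contains no projective curve.
\item Every finite dimensional representation of $\pi_1(Z^{an})$ in characteristic zero maps $\ker\theta$ to a finite group.
\end{enumerate}
\end{theorem}

For example, the theorem applies to the group $SO_n(\Z[1/p])$ of a sum of $n\geq5$ squares, for $p$ odd. Property (1) alone would say little, since the free fundamental groups of Mumford curves map onto any finitely generated group. Properties (2) and (3) rule out such constructions.

The theorem follows from a statement about Shimura varieties. Let $F$ be a totally real field. Consider a Shimura datum of Hodge type with adjoint group $Res_{F|\Q}\bG$, where $\bG$ is absolutely simple and is non compact at exactly one real place. Let $X$ be a connected component of the Shimura variety at a neat level $K$, let $d$ be its dimension, and let $X^*$ be its minimal compactification. An embedding $\iota:\ov\Q\to\ov\Q_p$ determines a place $v$ of $F$ and a totally definite inner form $\bJ$ of $\bG$, see section 2.

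\begin{theorem}\label{B}
Let $\iota_1,\dots,\iota_s$ be embeddings at distinct primes $p_1,\dots,p_s$, with associated pairs $(v_i,\bJ_i)$. Let $r_i$ be the rank of $\bJ_i$ over $F_{v_i}$, and let $2\leq k\leq\min(d,r_1,\dots,r_s)$. For a sufficiently small level $K$, there is a smooth complete intersection $Z$ of dimension $k$ in $X^*$, defined over $\ov\Q$ and contained in $X$, such that $\pi_1(Z(\C))=\pi_1(X(\C))$ and the following hold for every $i$.
\begin{enumerate}
\item Every point of $Z_i=Z\otimes_{\iota_i}\C_{p_i}$ has good and basic reduction.
\item The Rapoport--Zink covering defines a homomorphism $\theta_i:\pi_1(Z_i^{an})\to\bJ_i(F)$, whose image is a $v_i$-arithmetic lattice in $\bJ_i(F_{v_i})$.
\item If $\bG$ has real rank at least two, then every finite dimensional representation of $\pi_1(Z_i^{an})$ in characteristic zero maps $\ker\theta_i$ to a finite group.
\end{enumerate}
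\end{theorem}

So Cherednik's interchange of a real and a $p$-adic place holds for these Shimura varieties after passing to a complete intersection with the same complex fundamental group. In the Drinfeld case the rank equals $d$, and one can take $Z=X$.

We describe the method. On the Shimura variety, the non basic locus usually has full dimension. Under the Hodge--Tate period map it goes to a subset of codimension at least $r+1$ in the flag variety, so a general linear section of dimension $r$ avoids it. The sections which Scholze \cite{Sch} used as substitutes for the Hasse invariant let us replace the preimage of this linear section by an algebraic subvariety at finite level. The description of the Newton strata that we need is due to Caraiani--Scholze \cite{CS} and Chen--Fargues--Shen \cite{CFS}. Cutting a variety so as to avoid a bad locus while keeping its fundamental group is an old idea, used by Serre for finite groups and by Toledo \cite{To} for non uniform real lattices.

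This construction does not by itself exclude that the monodromy group has infinite index in the lattice. To deal with this, we study chains of projective curves in the basic locus. The group which they generate is open for the $p$-adic topology and unbounded, so a theorem of Tits applies to it. We then choose the complete intersection close to one containing such a chain.

The results are weaker than those for Drinfeld's space in two respects. We do not prove that $\ker\theta$ is trivial, and we do not determine the middle cohomology of $Z$. Exceptional groups and triality forms are not treated, since they have no Shimura data of Hodge type.

The article is organized as follows. In section 2 we recall the uniformization of the basic locus and bound the non basic locus in the flag variety. Section 3 constructs complete intersections in the basic locus, and section 4 computes their monodromy. Theorem \ref{B} is proved in section 5 and theorem \ref{A} in section 6.

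\section{Some Shimura varieties and their basic loci}

We view $\ov\Q$ as a subfield of $\C$. Let $\tau$ be a real embedding of $F$. Let $\bG$ be an absolutely simple adjoint group over $F$ which is compact at the other real places. Let $(G,\mathcal X)$ be a Shimura datum of Hodge type with $G^{ad}=Res_{F|\Q}\bG$, and fix an embedding into a Siegel datum of genus $g$. It gives an abelian scheme on each $Sh_K$ and an ample line bundle $\omega$ on $X^*$. The group $\Delta=\pi_1(X(\C))$ is an arithmetic subgroup of $\bG(F)$.

Fix $\iota:\ov\Q\to\ov\Q_p$, and let $v$ be the place of $F$ defined by $\iota\circ\tau$. The simple factors of $G^{ad}_{\Q_p}$ are indexed by the places $w|p$ of $F$. The Hodge cocharacter $\mu$ is non trivial only on the factor $w=v$.

Let $b$ be the basic class in Kottwitz's set $B(G,\mu^{-1})$, and $J_b$ the corresponding inner form of $G_{\Q_p}$. Let $I$ be the inner twist of $G$ which is compact modulo center at infinity, equal to $J_b$ at $p$, and trivial at the other primes. We write
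\[I^{ad}=Res_{F|\Q}\bJ,\qquad r=\mathrm{rank}_{F_v}\bJ.\]
A subgroup of $\bJ(F)$ is $v$-arithmetic if it is commensurable with $\bJ(O_F[1/v])$. Such a group is a finitely generated cocompact lattice in $\bJ(F_v)$.

From now on $K=K_pK^p$, with $K_p$ contained in a parahoric subgroup and $K^p$ sufficiently small. Analytic spaces are Berkovich spaces over $\C_p$, and a classical point is a $\C_p$-point. Let $Sh_K^b\subset Sh_K^{an}$ be the open subset of points with good and basic reduction. Let $\M$ be the local Shimura variety of level $K_p$ attached to $(G,b,\mu)$. It carries a continuous action of $J_b(\Q_p)$. We use the following form of Rapoport--Zink uniformization.

\begin{theorem}\label{unif}
The space $Sh_K^b$ is a disjoint union of open subspaces $\Gamma_K\backslash\M$, with $\Gamma_K=I(\Q)\cap hK^ph^{-1}$ for certain $h\in G(\A_f^p)$. Each $\Gamma_K$ acts freely and properly discontinuously on $\M$. The decomposition is compatible with the Hodge--Tate period maps. Over $\Gamma_K\backslash\M$, the tower of prime-to-$p$ level structures is induced from the covering $\M$ by $\gamma\mapsto h^{-1}\gamma h\in K^p$.
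\end{theorem}

For PEL data this is \cite{RZ} theorem 6.30. For data of Hodge type and arbitrary $p$ see \cite{PR,GLX,DHKZ1,DHKZ2}, and \cite{KMS} for the identification of the group $I$.

Let $\Fl$ be the flag variety attached to $(G,\mu)$. It has dimension $d$ and receives the Hodge--Tate period map $\pi_{HT}$ from the Shimura variety with infinite level at $p$ (\cite{CS} theorem 2.1.3). A point of $\Fl$ defines a modification of the trivial $G$-bundle on the Fargues--Fontaine curve. This decomposes the adic space $\Fl$ into Newton strata $\Fl^{b'}$, for $b'\in B(G,\mu^{-1})$. We need three facts, cf. \cite{CS} 3.5 and proposition 4.2.23, \cite{CFS} proposition 5.3, and \cite{Sh2} section 3.
\begin{itemize}
\item The union of the non basic strata is closed.
\item Each stratum is stable under specialization in the adic space.
\item A chain of specializations in $\Fl^{b'}$ has length at most $d-\langle2\rho,\nu_{b'}\rangle$.
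\end{itemize}
Here $\nu_{b'}$ is the dominant Newton point and $2\rho$ is the sum of the positive roots.

\begin{lemma}\label{good}
Let $x\in X(\ov\Q_p)$, with a lift $\tilde x$ to infinite level. If $\pi_{HT}(\tilde x)\in\Fl^b$, then $x\in Sh_K^b$.
\end{lemma}
\begin{proof}
Over a suitable finite extension of $\Q_p$, the point $x$ defines a semistable Galois representation with values in $G(\Q_p)$. The $G$-bundle attached to $\pi_{HT}(\tilde x)$ is the modification by its de Rham lattice. Hence the adjoint vector bundle is the one attached to the isocrystal $D_{st}(\mathrm{Lie}\,G)$, cf. \cite{FF} chapter 10. By assumption this isocrystal is isoclinic of slope zero.

The monodromy operator is an element $N$ of $D_{st}(\mathrm{Lie}\,G)$ with $\varphi(N)=p^{-1}N$, so it vanishes. The representation is therefore crystalline, and the abelian variety at $x$ has good reduction \cite{CI,Br}. The $G$-isocrystal of the reduction is basic, since its adjoint isocrystal has slope zero.
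\end{proof}

\begin{lemma}\label{codim}
If $b'\in B(G,\mu^{-1})$ is not basic, then $\langle2\rho,\nu_{b'}\rangle\geq r+1$.
\end{lemma}
\begin{proof}
We may pass to the adjoint group. There $b'$ is trivial on the factors $w\neq v$. Put $H=Res_{F_v|\Q_p}\bJ_{F_v}$. Twisting by $b$ turns $b'$ into a class in $B(H)$ with the same Newton point and with trivial Kottwitz invariant.

Let $\widetilde W=W_a\rtimes\Omega_H$ be the Iwahori--Weyl group of $H$ over $\breve\Q_p$, taken with respect to an alcove stable under the Frobenius $\sigma$. Every class in $B(H)$ is represented by an element of $\widetilde W$ whose length is the pairing of its Newton point with $2\rho$ (\cite{He}, \cite{HR} section 5). Let $y$ be such a representative of our class. Its image in the $\sigma$-coinvariants of $\Omega_H$ is trivial. After $\sigma$-conjugation by an element of $\Omega_H$, we may thus assume $y\in W_a$.

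Since $H$ is $\Q_p$-simple of rank $r$, the Frobenius has $r+1$ orbits on the simple affine reflections, and every proper $\sigma$-stable set of them generates a finite group. If $y$ had length at most $r$, a reduced expression would miss one orbit. Then $y$ would lie in a finite $\sigma$-stable subgroup, and its Newton point would be zero.
\end{proof}

\begin{proposition}\label{sigma}
Let $f:\Fl\to\P^M$ be a morphism over $\C_p$. Let $\Sigma\subset\P^M_{\ov\F_p}$ be the Zariski closure of the set of reductions of the points $f(y)$, for $y$ non basic. Then $\dim\Sigma\leq d-r-1$, or $\Sigma$ is empty.
\end{proposition}
\begin{proof}
The non basic locus is closed in the adic space, and the reduction map is spectral. So the set of reductions is pro-constructible, and it contains the generic points of its closure.

Let $\eta$ be the generic point of a component of $\Sigma$ of dimension $e$. It comes from some $y\in\Fl^{b'}$ with $b'$ non basic. The residue field of the valuation ring of $y$ contains the residue field of $\eta$. It therefore has a valuation of rank at least $e$ which is trivial on $\ov\F_p$. As $\Fl$ is proper, composing valuations gives a chain of specializations of $y$ of length $e$, and this chain lies in $\Fl^{b'}$. Now apply lemma \ref{codim}.
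\end{proof}

\section{Complete intersections in the basic locus}

Let $s_0,\dots,s_M$, with $M=2^g-1$, be the Pl\"ucker coordinates on the Lagrangian Grassmannian which correspond to the coordinate Lagrangians. They have no common zero, even modulo $p$, and they define a morphism $f:\Fl\to\P^M$. We assume that $K_p$ maps to the principal congruence subgroup of level $p$. Then the reduction of $f(\pi_{HT}(\tilde x))$ depends only on the image $x$ of $\tilde x$ at level $K_p$. We denote it by $\ov f(x)$. In the same way we get a map $\ov f$ on $\M$, which is invariant under $J_b(\Q_p)$.

\begin{proposition}[Scholze]\label{model}
If $K_p$ is sufficiently small, there are a flat projective model $\fX$ of $X^*_{\C_p}$ over $O_{\C_p}$, an ample line bundle $\fL$ on $\fX$ extending $\omega$, and sections $\ov s_0,\dots,\ov s_M$ generating $\fL$ on the special fiber, such that
\[\ov f(x)=[\ov s_0:\dots:\ov s_M](\mathrm{sp}(x))\qquad\text{for all }x\in X^{an}.\]
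The same $K_p$ works when $K^p$ is replaced by a smaller group.
\end{proposition}
\begin{proof}
This is the construction in the proof of \cite{Sch} theorem 4.3.1. On the minimal compactification of the Siegel variety at infinite level, the $s_j$ pull back to sections of $\omega$. By \cite{Sch} theorem 3.3.18, the subset where $|s_j|$ is maximal is affinoid perfectoid, it comes from an affinoid at finite level, and the functions from finite levels are dense on it. So on each of these subsets all the $s_i$ can be approximated at some finite level.

Pull these affinoids and approximations back along the finite map from $X^*$. Then \cite{Sch} lemma 2.1.1 gives a formal model with an ample line bundle, on whose special fiber the approximations glue. This model is algebraic by formal GAGA.
\end{proof}

Fix $k$ with $2\leq k\leq\min(d,r)$ and put $m=d-k$. By proposition \ref{sigma} we can choose linear forms $\lambda_1,\dots,\lambda_m$ on $\P^M_{\ov\F_p}$ whose common zero locus $L$ does not meet $\Sigma$. Let $\ov t_i=\lambda_i(\ov s_0,\dots,\ov s_M)$. Let $U\subset X^{*,an}$ be the open subset of points which specialize into $\{\ov t_1=\dots=\ov t_m=0\}$. Put
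\[\M_L=\{y\in\M\mid \ov f(y)\in L\}.\]
This is an open subset of $\M$, stable under $J_b(\Q_p)$.

\begin{proposition}\label{U}
The set $U$ is contained in $X^{an}\cap Sh_K^b$. It is the intersection of $X^{an}$ with the union of the spaces $\Gamma_K\backslash\M_L$.
\end{proposition}
\begin{proof}
The complement of $Sh_K^b$ in $X^{*,an}$ is the union of two strictly analytic domains. One is the preimage of the tube over the boundary of the integral Siegel minimal compactification. The other is the tube over the non basic locus of an integral model of the Shimura variety. If $U$ met one of them, the intersection would contain a point $x\in X(\ov\Q_p)$, because such points are dense among the classical points. Since $\ov f(x)\in L$ and $L\cap\Sigma=\emptyset$, the Hodge--Tate period of $x$ is basic. This contradicts lemma \ref{good}. The second assertion follows from the first and proposition \ref{model}.
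\end{proof}

\begin{definition}
A tuple $t=(t_1,\dots,t_m)$ of sections of $\fL^N$ on $\fX$ is \emph{admissible} if $t_i$ reduces to $\ov t_i^{\,N}$ for every $i$. Its zero locus in $X^*_{\C_p}$ is denoted by $Z_t$.
\end{definition}

For admissible $t$ the scheme $Z_t$ is projective and non empty, and $Z_t^{an}\subset U$. The admissible tuples form an open subset of $H^0(X^*_{\C_p},\omega^N)^m$ for the $p$-adic topology.

\begin{lemma}\label{ext}
Let $Y\subset X^*_{\C_p}$ be a closed subscheme, possibly empty, with $Y^{an}\subset U$. For all large $N$, the admissible tuples vanishing on $Y$ form a non empty open subset of the space of all tuples vanishing on $Y$. In particular they are Zariski dense in it.
\end{lemma}
\begin{proof}
Let $\mathcal I$ be the ideal of the schematic closure $\mathfrak Y$ of $Y$ in $\fX$. The scheme $\mathfrak Y$ is flat and of finite type over a valuation ring, hence of finite presentation. So $\mathcal I$ is coherent and flat over $O_{\C_p}$, and its reduction $\ov{\mathcal I}$ is the ideal of the special fiber of $\mathfrak Y$.

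Each $\ov t_i$ vanishes on the support of this special fiber. Thus $\ov t_i^{\,N}$ is a section of $\ov{\mathcal I}\otimes\fL^N$ for large $N$. For large $N$ this sheaf also has no higher cohomology. By cohomology and base change, its sections lift to sections of $\mathcal I\otimes\fL^N$.
\end{proof}

\section{A monodromy theorem}

Fix a classical point of $U$. It lies in one of the spaces $\Gamma_K\backslash\M_L$, and we fix a lift $x\in\M_L$. Let $Y$ be a connected analytic space with a map to $\Gamma_K\backslash\M$. Its \emph{monodromy group} is the stabilizer in $\Gamma_K$ of a connected component of $Y\times_{\Gamma_K\backslash\M}\M$. It is well defined up to conjugation. When $Y$ is smooth, it is the image of $\pi_1(Y)$.

\begin{lemma}\label{bounds}
The image in $\bJ(F)$ of the monodromy group of $Y$ is contained in a $v$-arithmetic group. It is infinite if $Y$ is a smooth projective curve and the map is not constant.
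\end{lemma}
\begin{proof}
The group $\Gamma_K$ is bounded away from $p$. Let $w|p$ be different from $v$. Since $\mu$ is trivial on the factor $w$, the local Shimura variety of this factor is a discrete set, on which $\bJ(F_w)$ acts with compact stabilizers. The space $\M$ maps equivariantly to it. So the stabilizer of a connected subset of $\M$ is bounded at $w$. This proves the first assertion.

Let $Y$ be a curve for which the image is finite, and let $\ell\neq p$. By theorem \ref{unif}, the $\ell$-adic monodromy of $Y$ in $G^{ad}(\Q_\ell)$ is finite. Choose an isomorphism $\C_p\simeq\C$ over $\ov\Q$. The fundamental group of a complex component of $Sh_K$ embeds in $G^{ad}(\Q_\ell)$. Hence a finite covering of $Y(\C)$ lifts to a bounded symmetric domain, and the map is constant.
\end{proof}

We call two classical points of $\M_L$ \emph{linked} if there is a morphism from a connected smooth projective curve $C$ to $\Gamma_K\backslash\M_L$ such that both points lie in the image of one connected component of $C^{an}\times_{\Gamma_K\backslash\M_L}\M_L$.

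This notion does not change when $\Gamma_K$ is replaced by a subgroup of finite index, because a finite covering of a projective curve is projective. Every element of $I(\Q)$ preserves $\M_L$ and commensurates $\Gamma_K$. Therefore $I(\Q)$ preserves the equivalence relation $\sim$ generated by linking.

\begin{lemma}\label{open}
Every classical point sufficiently close to $x$ is linked to $x$.
\end{lemma}
\begin{proof}
We identify a neighborhood of $x$ with its image in $U$. By lemma \ref{ext} there is an admissible tuple $(t_1,\dots,t_m)$ which vanishes to order two at $x$, with $\omega^N$ very ample. Put $t_i=0$ for $m<i\leq d-1$.

Choose sections $u_0,\dots,u_d$ of $\omega^N$ such that the functions $z_j=u_j/u_0$ identify a small neighborhood of $x$ with the closed unit polydisc centered at $x$. The $q_i=t_i/u_0$ are power series in $(z_1,\dots,z_d)^2$. Let $A>0$ bound their Gauss norms. Choose $\delta\in\C_p^\times$ so small that $\delta u_1,\dots,\delta u_d$ are sections of $\fL^N$ with zero reduction. Let $B$ be a closed polydisc around $x$ of radius $\varepsilon\in|\C_p^\times|$, with $\varepsilon<\min(1,|\delta|/A)$.

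Let $x'\neq x$ be a classical point of $B$. After changing $u_1,\dots,u_d$ by a matrix in $GL_d(O_{\C_p})$, we have $z(x')=(0,\dots,0,a)$. Put
\[t_i'=t_i+\delta u_i-\frac{q_i(x')}{a}\,u_d,\qquad 1\leq i\leq d-1.\]
These sections vanish at $x$ and at $x'$. Since $|q_i(x')/a|\leq A\varepsilon<|\delta|$, the tuple $(t_1',\dots,t_m')$ is admissible. So the common zero locus $V$ of all the $t_i'$ is a projective scheme contained in $U$.

On $B$ the map
\[\Big(\frac{t_1'}{\delta u_0},\dots,\frac{t'_{d-1}}{\delta u_0},\,z_d\Big)\]
differs from the identity by terms of norm less than $\varepsilon$. It is therefore an automorphism of $B$. Thus $V^{an}\cap B$ is a disc containing $x$ and $x'$. The irreducible component of $V$ which contains this disc is a curve, and its normalization links $x$ to $x'$.
\end{proof}

\begin{proposition}\label{curve}
There is a connected reduced projective curve $Y$ with $Y^{an}\subset U$ whose monodromy group contains the image of a $v$-arithmetic subgroup $\Gamma_1$ of $\bJ^{sc}(F)$.
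\end{proposition}
\begin{proof}
Let $H\subset I(\Q)$ be the stabilizer of the equivalence class of $x$. Let $H'$ be its preimage in $\bJ^{sc}(F)$, and $\ov H$ the closure of $H'$ in $\prod_{w|p}\bJ^{sc}(F_w)$. By lemma \ref{open} and the continuity of the action, $H'$ contains $\bJ^{sc}(F)\cap K_0$ for some compact open subgroup $K_0$ of this product. By weak approximation $\ov H$ contains $K_0$. Hence $\ov H=H'K_0$ is open and
\[H'=\bJ^{sc}(F)\cap\ov H.\]

The group $H$ contains the monodromy group of a non constant curve through $x$. By lemma \ref{bounds}, the image of $H$ in $\bJ(F_v)$ contains an infinite discrete subgroup, so it is unbounded. This image normalizes the open subgroup $\ov H_v=\ov H\cap\bJ^{sc}(F_v)$. The normalizer of a compact open subgroup is bounded, because it preserves a non empty bounded set of fixed points in the building. So $\ov H_v$ is not compact.

By a theorem of Tits \cite{Pr}, every proper open subgroup of $\bJ^{sc}(F_v)$ is compact. It follows that $\ov H_v=\bJ^{sc}(F_v)$. Therefore $H'$ contains a $v$-arithmetic subgroup $\Gamma_1$, which we may take to map into $\Gamma_K$.

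Let $\gamma_1,\dots,\gamma_n$ generate $\Gamma_1$. For each $j$ the relation $x\sim\gamma_jx$ is given by a finite chain of curves. Let $Y$ be the union of the images of all these curves. It is connected and lies in $U$ by proposition \ref{U}. In its preimage in $\M$, the points $x$ and $\gamma_jx$ lie in one connected component.
\end{proof}

The curve $Y$ may be too singular to lie on a smooth variety of dimension $k$. We put it on a normal one and then deform.

\begin{theorem}\label{mono}
For every large $N$ there is a non empty open set $S$ of admissible tuples with the following property. For $t\in S$, the scheme $Z_t$ is connected, and the image of its monodromy group in $\bJ(F)$ is $v$-arithmetic.
\end{theorem}
\begin{proof}
Every $Z_t$ is connected, as it is cut out by $m<d$ hyperplanes in the irreducible projective variety $X^*$. Let $Y$, $\Gamma_1$ and $\gamma_j$ be as above. By lemma \ref{bounds} it suffices to arrange that the monodromy group of $Z_t$ contains the image of $\Gamma_1$.

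For large $N$, a general tuple vanishing on $Y$ cuts out a scheme of dimension $k$ which, inside $X$, is smooth away from $Y$ and at the generic points of $Y$. By lemma \ref{ext} there is an admissible tuple $t_0$ of this kind. Then $Z_{t_0}\subset X$ is a local complete intersection of dimension $k\geq2$ with isolated singularities. Hence it is normal.

Let $S$ be a polydisc of admissible tuples centered at $t_0$. Let $\mathcal E\to S$ be the pullback of the covering $\M$ to the total space of the family $(Z_t)_{t\in S}$. The connected component of $\mathcal E_{t_0}$ through $x$ is stable under $\Gamma_1$. It is normal, so its smooth locus is connected, cf. \cite{Co}. Choose a classical point $e$ in this smooth locus. Choose also finitely many connected affinoid domains $V_a$ in it whose union is connected and contains $e$ and all the $\gamma_je$.

The map $\mathcal E\to S$ is smooth along the $V_a$. By the tubular neighborhood theorem (\cite{Ki} theorem 1.18), after refining the $V_a$ and shrinking $S$, each $V_a$ is the fiber of an affinoid domain $W_a\subset\mathcal E$ with $W_a\simeq V_a\times S$ over $S$. In particular the fibers of $W_a$ over classical points are connected.

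Take a local section of $\mathcal E\to S$ through a classical point of each non empty intersection $V_a\cap V_{a'}$. After shrinking $S$ it stays in $W_a\cap W_{a'}$. So the fibers of $\bigcup_aW_a$ over classical points are connected. Finally take a local section $t\mapsto e(t)$ through $e$. After shrinking $S$ again, $e(t)$ and all the $\gamma_je(t)$ lie in $\bigcup_aW_a$. Thus $\Gamma_1$ stabilizes the component of $\mathcal E_t$ through $e(t)$.
\end{proof}

\section{Uniformization I: complete intersections}

\begin{proof}[Proof of theorem \ref{B}]
Choose $K$ so that theorem \ref{unif} and proposition \ref{model} apply at all the $p_i$. Choose $N$ so large that $\omega^N$ is very ample and theorem \ref{mono} applies at each $p_i$. We get open sets
\[S_i\subset H^0(X^*,\omega^N)^m\otimes_{\iota_i}\C_{p_i}.\]

Let $\mathcal V$ be the Zariski open set of tuples whose zero locus is smooth of dimension $k$ and disjoint from the boundary. It is defined over $\ov\Q$. It is non empty by Bertini's theorem, since the admissible tuples are Zariski dense and their zero loci avoid the boundary. Each $S_i\cap\mathcal V$ contains a tuple defined over $\ov\Q$. By weak approximation in a number field containing the coordinates of these tuples, there is one tuple $t$ over $\ov\Q$ which lies in $\mathcal V$ and in all the $S_i$. Put $Z=Z_t$. Assertions (1) and (2) follow from proposition \ref{U} and theorem \ref{mono}.

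A general linear section of dimension at least two of a smooth quasi-projective complex variety has the same fundamental group as the variety (\cite{GM} II.1.2). The family of zero loci is topologically locally trivial over the connected space $\mathcal V(\C)$. Hence $\pi_1(Z(\C))=\Delta$.

We prove (3), dropping the index $i$. Put $\Lambda=\pi_1(Z^{an})$. A finite topological covering of $Z^{an}$ is finite \'etale, hence algebraic. So there is a surjection of profinite completions
\[\wh\Delta\longrightarrow\wh\Lambda.\]
Let $\varrho$ be a representation of $\Lambda$ of dimension $n$ in characteristic zero. As $\Lambda$ is finitely generated, Cassels' embedding theorem \cite{Ca} lets us assume that $\varrho$ takes values in $GL_n(\Z_\ell)$ for some prime $\ell\neq p$. Then $\varrho$ extends to $\wh\Lambda$ and gives a continuous representation $\wh\varrho$ of $\wh\Delta$.

Let $m_\ell:\wh\Delta\to\bG(F\otimes\Q_\ell)$ be the monodromy of the Shimura tower. By theorem \ref{unif} it factors through $\wh\Lambda$. On $\Lambda$ it is conjugate to the composite of $\theta$ with the embedding $\bJ(F)\subset\bG(F\otimes\Q_\ell)$. So $\varrho(\ker\theta)\subset\wh\varrho(\ker m_\ell)$, and it suffices to show that the latter group is finite.

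Now we use that the real rank is at least two. By Margulis' superrigidity theorem (\cite{Ma} chapter VIII, theorem B), there is a subgroup $\Delta_1\subset\Delta$ of finite index, lifting to an arithmetic subgroup of $\bG^{sc}(F)$, on which $\wh\varrho$ agrees with an algebraic representation $\phi$ of $Res_{F|\Q}\bG^{sc}$. By continuity, the restriction of $\wh\varrho$ to the open subgroup $\wh\Delta_1$ is the composite
\[\wh\Delta_1\longrightarrow\bG^{sc}(F\otimes\Q_\ell)\stackrel{\phi}{\longrightarrow}GL_n(\Q_\ell).\]
The first map sends $\wh\Delta_1\cap\ker m_\ell$ into the finite center. This proves (3).
\end{proof}

\section{Uniformization II: lattices in classical groups}

It remains to show that every lattice in theorem \ref{A} arises from a Shimura datum as in section 2.

\begin{proof}[Proof of theorem \ref{A}]
If $J$ has type $A_2$, then $J=PGL_3$. We take $Z=\Gamma'\backslash\Omega^2_E$ for a torsion free subgroup $\Gamma'$ of finite index. This is a projective variety with ample canonical bundle \cite{Mus,Ku}. Drinfeld's space is Stein and retracts onto the building \cite{Be}, so all the assertions hold. From now on we exclude this type.

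By Margulis' arithmeticity theorem (\cite{Ma} chapter IX), there are a totally real field $F$, an absolutely simple adjoint group $\bJ$ over $F$ which is compact at all real places, and a place $v$, such that $(E,J)\simeq(F_v,\bJ_{F_v})$ and $\Gamma$ is commensurable with $\bJ(O_F[1/v])$. Choose a real embedding $\tau$, and choose $\iota$ so that $\iota\circ\tau$ induces $v$.

Choose a minuscule coweight $\mu$ of $\bJ_\tau$ as in the following table. In type $D_4$ we number the nodes so that the first one is fixed by the Galois group. This is possible because $\Gamma$ is not trialitarian.
\[
\begin{array}{c|c|c|c}
\text{type}&\mu&\text{twist of }\bJ_\tau\text{ by }\mu(-1)&d\\ \hline
A_n,\ n\geq3&\varpi_2^\vee&\mathfrak{su}(2,n-1)&2(n-1)\\
B_n,\ n\geq2&\varpi_1^\vee&\mathfrak{so}(2,2n-1)&2n-1\\
C_n,\ n\geq3&\varpi_n^\vee&\mathfrak{sp}_{2n}(\R)&n(n+1)/2\\
D_n,\ n\geq4&\varpi_1^\vee&\mathfrak{so}(2,2n-2)&2n-2
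\end{array}
\]
In each case the real rank is at least two, and $d\geq n\geq r$.

Let $P$ be the algebraic fundamental group of $\bJ$. By \cite{Ko} sections 1 and 2, there is an exact sequence
\[H^1(F,\bJ)\longrightarrow\bigoplus_wH^1(F_w,\bJ)\longrightarrow P_{Gal(\ov F/F)},\]
and $H^1(F_v,\bJ)=P_{Gal(\ov F_v/F_v)}$. We prescribe local classes as follows. At $\tau$ we take the class of $\mu(-1)$, whose invariant is the image of $\mu$. At $v$ we take the class of $\mu$, which is cancelled by twisting with the basic element for $\mu^{-1}$. At all other places we take the trivial class.

The sum of the invariants is the image of $2\mu$. It vanishes, because $\bJ_\tau$ is compact and so complex conjugation acts on $P$ by $-1$. We obtain an inner form $\bG$ of $\bJ$, and $\mu$ defines an adjoint Shimura datum on $Res_{F|\Q}\bG$ of type $A$, $B$, $C$ or $D^{\R}$. By \cite{De} proposition 2.3.10, it is the adjoint datum of a datum $(G,\mathcal X)$ of Hodge type.

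Let $I$ be the inner twist attached to this datum and to $\iota$ in section 2. By construction, $I^{ad}$ is an inner twist of $Res_{F|\Q}\bJ$ which is trivial at every place. By the Hasse principle for adjoint groups it is isomorphic to $Res_{F|\Q}\bJ$.

Theorem \ref{B}, with $s=1$ and $k=r$, now gives a variety $Z$ and a homomorphism $\theta$ whose image is commensurable with $\Gamma$. The canonical bundle of $X$ is ample on every projective subvariety, so that of $Z$ is ample by adjunction. Replace $Z$ by the finite covering defined by $\theta^{-1}(\Gamma)$. Then (1) holds. Property (3) passes to this subgroup of finite index by induction of representations, and (2) follows from lemma \ref{bounds}.
\end{proof}

\end{document}
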